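\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title[Skew mean curvature flow with conical data]{Global regularity of skew mean curvature flow for critical perturbations of small cones in $d\ge3$ dimensions}
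\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The skew mean curvature flow moves a $d$-dimensional submanifold of $\R^{d+2}$ by its mean curvature vector, turned through a right angle in the normal plane. For $d\ge3$ we prove global regularity for data which are asymptotic to a cone of small slope, up to a perturbation that is small in the Sobolev space of critical order. The perturbation scatters, and the solution converges uniformly to a self-similar solution. Unless the cone is flat, the curvature of these data has infinite norm in $\dot H^{d/2-1}$. This extends the small data theorem of Huang, Li and Tataru \cite{HLT}.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_t=F(t,\R^d)$ be a family of oriented immersed submanifolds of $\R^{d+2}$, with metric $g$, second fundamental form $\la$ and mean curvature vector $H$. We write $i$ for the positive rotation by $\pi/2$ in the normal planes. The skew mean curvature flow (SMCF) is the problem
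\begin{equation}\label{smcf}
(\pa_tF)^\perp=iH,\qquad F(0)=F_0 .
\end{equation}
For $d=1$ it is the vortex filament equation. For $d\ge2$ it is a quasilinear Schr\"odinger system. Parabolic dilations preserve \eqref{smcf}, and the critical Sobolev spaces are $\dot H^{d/2+1}$ for $F$ and $\dot H^{d/2-1}$ for $\la$.

We review the earlier results. Song \cite{Song} constructed smooth local solutions for closed manifolds, and Huang and Tataru \cite{HT1,HT2,HT3} developed the local theory in Sobolev spaces. Li \cite{Li1,Li2} proved the global stability of planes under regular perturbations. Huang, Li and Tataru \cite{HLT} obtained global regularity and scattering in dimensions $d\ge4$ for curvature small in $H^s$, where $s\ge3$ if $d=4$ and $s>\frac{d+1}2+\frac1{2(d-1)}$ if $d\ge5$. Ifrim and Tataru \cite{IT} treated general cubic quasilinear Schr\"odinger equations half a derivative above scaling. For SMCF, global well-posedness for curvature small in the critical Besov space $\dot B^{d/2-1}_{2,1}$ is due to Lai, Shao, Zhang and Zhou \cite{LSZZ} for $d\ge5$, and to Shao, Zhang and Zhou \cite{SZZ} for $d\ge3$. Surfaces behave differently at low regularity \cite{SZZ2}.

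All these global results have $\la(0)\in L^d$, and this would remain true for data in $\dot H^{d/2-1}$. A nonflat cone has curvature of size $|x|^{-1}$, so it is excluded however small its slope. Cones are nevertheless the natural scale invariant data. The corresponding self-similar solutions, and their stability, were studied in \cite{GRV,BV} for the vortex filament equation and in \cite{EH,KL} for mean curvature flow.

\subsection{The main result}
We call an immersion $F:\R^d\to\R^{d+2}$ \emph{regular} if $g\ge cI_d$ for some $c>0$, $\pa F\in L^\infty$, and $\pa^{n+1}F\in L^2$ for all $n\ge d$. A solution is regular if these bounds hold locally uniformly in time in the parametrization with $\pa_tF=iH$. We consider $t\ge0$; reversing the orientation reverses time.

\begin{thm}[Global regularity and scattering near small cones]\label{main}
Let $d\ge3$. There are $M\in\mathbb N$ and $\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$. Let $u_0\in C^\infty(\R^d;\R^2)$ satisfy
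\[
u_0(rx)=ru_0(x)\quad(r\ge1,\ |x|\ge1),\qquad \|u_0\|_{C^M(|x|\le2)}\le\eta .
\]
Let $F_0=(x,u_0(x))+f(x)$, where $f\in H^\infty(\R^d;\R^{d+2})$ and
\begin{equation}\label{data}
\|f\|_{H^{d/2+1}}\le\eta,\qquad \tfrac12I_d\le g(0)\le2I_d .
\end{equation}
\begin{enumerate}
\item[(a)] The problem \eqref{smcf} has a unique global regular solution $\Sigma_t$, and
\begin{equation}\label{curv}
\sup_{t,x}|\la|\ls\eta+(\eta\|f\|_{H^{d/2+3}})^{1/2}.
\end{equation}
\item[(b)] Let $U_t$ be the solution with $f=0$. There are parametrizations $F(t)$ of $\Sigma_t$ and $F^0(t)$ of $U_t$, with metrics within $C\eta$ of $I_d$, and a solution $\zeta$ of the linearization \eqref{lin} of the flow at $U$, such that
\[
\sup_t\|F(t)-F^0(t)\|_{H^{d/2+1}}\ls\eta,\qquad
\lim_{t\to\infty}\|F(t)-F^0(t)-\zeta(t)\|_{H^{d/2+1}}=0 .
\]
\item[(c)] There is a smooth entire graph $S$, depending only on the asymptotic cone of $u_0$, such that $\sqrt t\,S$ solves SMCF and converges uniformly to this cone as $t\to0$. The Hausdorff distance between $\Sigma_t$ and $\sqrt t\,S$ tends to zero as $t\to\infty$.
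\end{enumerate}
\end{thm}

No weight is imposed on $f$, and $\pa f$ need not be small pointwise. The convergence in (c) is without rescaling. If $u_0=0$, then $\zeta=e^{it\Delta}\zeta_+$, and scaling removes the low frequency hypothesis.

\begin{cor}\label{flat}
Let $d\ge3$. Suppose that $\pa^2F_0\in H^\infty$, $\pa F_0\to(I_d,0)$ at infinity, $\frac23I_d\le g(0)\le\frac32I_d$, and $\|\pa^2F_0\|_{\dot H^{d/2-1}}$ is sufficiently small. Then \eqref{smcf} has a global regular solution with bounded curvature.
\end{cor}

This contains the global regularity of smooth solutions in \cite{HLT}. The main point of Theorem~\ref{main} is that $u_0$ may be nonflat.

\begin{rem}\label{rough}
For $f\in H^{d/2+1}$ satisfying \eqref{data}, the solutions with frequency truncated data converge to a global strong solution for which (b) and (c) hold. We do not prove uniqueness or continuous dependence for these rough solutions.
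\end{rem}

\begin{rem}
The strongest natural statement would allow $d=2$, an unsmoothed vertex, and any $f$ small in the homogeneous space $\dot H^{d/2+1}$. We do not reach it. The condition $d\ge3$ is used in Sections~\ref{s:cone} and \ref{s:mor}. The smoothing of the vertex and the smallness of $f$ in $L^2$ let us assign low frequencies to the cone and high frequencies to the perturbation.
\end{rem}

\subsection{An outline of the proof}
We place the solution in a continuous family of exact solutions $\Sigma^k$, $k\in\R$, whose data are smooth at scale $e^{-k}$. The normal velocity $\phi^k$ of this family solves the linearized equation and serves as a Littlewood--Paley piece. Such families are used in \cite[Section 7]{HLT} to construct rough solutions, and $L^2$ bounds for normal variations are used in \cite{SZZ2} to compare solutions.

\medskip\emph{1. The conical solution.} For $k\le0$ the family consists of dilates of $U$, and $\phi^k$ is the Jacobi field of scaling, as in \cite{EH}. This field has compactly supported data. We prove its decay with a geometric version of the classical operator $x+2it\na$, and recover $\la$ by integrating in $k$ (Section~\ref{s:cone}).

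\medskip\emph{2. The gauge.} We transport coordinates and frames in $k$, starting from the scale $\sqrt{1+t}$ (Section~\ref{s:gauge}). This is modelled on Tao's caloric gauge \cite{Tao}. The contributions of the different scales to the Christoffel symbols are summable, except for a conical term of size $|x|^{-1}$ which involves only angular directions.

\medskip\emph{3. Morawetz estimates.} Bilinear estimates come from the interaction Morawetz method of \cite{CKSTT,PV}, which was brought to quasilinear equations in \cite{IT} and to SMCF in \cite{LSZZ,SZZ}. As in the work of Hassell, Tao and Wunsch \cite{HTW} on fixed conic manifolds, a one-particle estimate absorbs the angular term (Section~\ref{s:mor}).

\medskip\emph{4. The linearized equation.} Morawetz estimates control derivatives of $\phi^k$, but not the potential term $\la*\la*\phi^k$. For this we build a parametrix in which each frequency evolves on its own member of the family (Section~\ref{s:lin}). The bootstrap is closed in Section~\ref{s:end}.

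\medskip
Throughout,
\[
\ep=\sqrt\eta,\qquad \mu_k=e^k,\qquad N=10d,\qquad 2^*=\tfrac{2d}{d-2}.
\]
Implicit constants depend only on $d$, except in the qualitative Lemma~\ref{local}.

\section{The differentiated equations and local solutions}

We use $\na$ for the connection on normal-valued tensors, $\br{\cdot,\cdot}$ for the real inner product, and $*$ for contractions, possibly involving $i$. Suppose that $\Sigma$ moves with normal velocity $Y$ in a parameter $\tau$. Let $D_\tau$ be the derivative along normal trajectories, and let $\na_\tau$ be the metric connection obtained by projecting $D_\tau$ on the tangent and normal spaces. Then
\begin{equation}\label{var}
D_\tau g=-2\br{Y,\la},\quad \na_\tau\la=\na^2Y+\la*\la*Y,\quad
[\na_\tau,\na]\psi=Y*\la*\na\psi+\na Y*\la*\psi .
\end{equation}
In particular SMCF preserves the volume form. Put $\PP=\na_t-i\Delta$. The normal and tangential curvatures in the directions $(t,\alpha)$ are, up to sign,
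\begin{align*}
\br{\na^\beta H,\la_{\alpha\beta}}&=\na^\beta\br{H,\la_{\alpha\beta}}-\tfrac12\na_\alpha|H|^2,\\
\br{i\na_\beta H,\la_{\alpha\gamma}}-\br{i\na_\gamma H,\la_{\alpha\beta}}&=\na_\beta\br{iH,\la_{\alpha\gamma}}-\na_\gamma\br{iH,\la_{\alpha\beta}},
\end{align*}
by the Codazzi equations; the first identity appears in \cite{HLT}. Together with the Gauss and Ricci equations this gives
\begin{equation}\label{comm}
[\PP,\na]\psi=\la*\la*\na\psi+\na(\la*\la)*\psi .
\end{equation}
It will matter that the last coefficient is a total derivative.

For a family of solutions $\Sigma^k_t$ with normal velocity $\phi$ in $k$, the normal and tangential parts of $[D_t,D_k]F$ give
\begin{equation}\label{lin}
\LL\phi:=\PP\phi-i\la^{\alpha\beta}\br{\la_{\alpha\beta},\phi}=0,\qquad [D_t,D_k]=\phi*\na\la+\na\phi*\la .
\end{equation}
Using also Simons' identity, and summing over $n_1+n_2+n_3=n$, we have
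\begin{align}
\PP\na^n\psi&=\sum\na^{n_1}\la*\na^{n_2}\la*\na^{n_3}\psi,\qquad\psi\in\{\la,\phi\},\label{Pn}\\
\na_k\na^n\la&=\na^{n+2}\phi+\sum\na^{n_1}\la*\na^{n_2}\la*\na^{n_3}\phi .\label{kn}
\end{align}

Hamilton's interpolation inequality \cite[Section 12]{Ham} states that
\[
\|\na^j\psi\|_{2n/j}\ls\|\psi\|_\infty^{1-j/n}\|\na^n\psi\|_2^{j/n}
\]
on closed manifolds, with a constant independent of the metric and connection. For $n\ge d$ it also holds for $\la$ and for $H^\infty$ fields on a regular immersion. Indeed, all the norms are finite by the Gagliardo--Nirenberg inequality, so cutoffs can be removed in its proof by integration by parts. Hence, as in \cite{Song},
\begin{equation}\label{en}
\tfrac d{dt}\|\na^n\la\|_2\le C_n\|\la\|_\infty^2\|\na^n\la\|_2,\qquad n\ge d .
\end{equation}

\begin{lemma}[Local solutions]\label{local}
Let $F_0$ be regular, with $\pa F_0$ sufficiently close to $(I_d,0)$ outside a compact set.
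\begin{enumerate}
\item[(a)] There is a unique regular solution, and it continues as long as $\la$ is bounded. Its bounds on $[0,T]$ depend only on $T$, on $\sup|\la|$, and on the bounds for $F_0$.
\item[(b)] If the data vary smoothly in $F_0+H^\infty$ with a parameter $k$, then the solutions are $C^1$ in $k$ in every $H^n$, and $\phi\in C_tH^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{Song}, a smooth immersion of a closed oriented manifold generates a smooth solution, for a time depending only on its volume, $\|H\|_{L^{d+\delta}}$ (with $\delta>0$ small) and $\|\la\|_{H^{[d/2]+1}}$. Cut $F_0$ off to the plane in $R\le|x|\le2R$, and insert it into a flat part of a fixed closed hypersurface dilated by $R$. The norms $\|\la\|_\infty$ and $\|\na^n\la\|_2$, $n\ge d$, are bounded uniformly in $R$.

We have $\frac d{dt}\|\la\|_\infty\ls\|\na^2\la\|_\infty+\|\la\|_\infty^3$. Also $\|\na^2\la\|_\infty$ is controlled by $\|\la\|_\infty$ and $\|\na^{2d}\la\|_2$, by Hamilton's inequality and Sobolev embedding on small graphical balls. With \eqref{en}, this gives a lifespan and curvature bounds independent of $R$. Integrating $\pa_tF=iH$ and its derivatives gives the coordinate bounds. A subsequence converges as $R\to\infty$ to a regular solution. The same estimates prove the remaining bounds in (a). Since $\pa F(t)-\pa F_0$ vanishes at infinity, the construction can be restarted.

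Now take two regular solutions whose data differ by $O(h)$ in $H^\infty$. Their difference is bounded in $H^\infty$ by Taylor's formula in time, because $\pa_t^dF\in H^\infty$. While they are close, one is the normal graph of a field $v\in H^\infty$ over the other, and
\[
|\LL v|\ls|v|^2+|\na v|^2+|\na^2v|^2 .
\]
Interpolation with a high norm gives $\|\LL v\|_2\ls\|v\|_2^{3/2}$. By Gronwall's inequality $\|v\|_2\ls h$, and $v$ differs from the solution of \eqref{lin} with the same data by $O(h^{3/2})$ in $L^2$. By interpolation this error is $o(h)$ in every $H^n$. Uniqueness and (b) follow.
\end{proof}

\section{Decay estimates for conical data}\label{s:cone}

Let $U_t$ be the solution with $f=0$, and put $U^k_t=\mu_k^{-1}U_{\mu_k^2t}$. The normal velocity of this family is the corresponding dilate of
\[
Z=2t\,iH-F^\perp .
\]
Thus $\LL Z=0$. Since $Z(0)$ is supported in $|x|\le1$, Lemma~\ref{local} gives $Z\in C_tH^\infty$. In this section $x$ is the projection to $\R^d$, and
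\[
\ZZ(t,x)=\sum_{n\le2N}\ \sup_{|y-x|\le1}|\na^nZ(t,y)| .
\]

\begin{prop}\label{cone}
The solution $U$ is global and is the graph of a function $u$ with $|\pa u|\ls\eta$. Moreover,
\begin{gather}
\|(1+t+|x|)^{7/8}\ZZ(t)\|_{L^{2^*}\cap L^\infty}\ls\eta,\qquad \ZZ\ls\eta\br x^{-2}\ \text{ for }t\le1,\label{Zdec}\\
|\na^n\la(t,x)|\ls\int_0^1\mu^n\ZZ(\mu^2t,\mu x)\,d\mu,\qquad n\le2N-2,\label{laZ}\\
\|\na^n\la(t)\|_2+\br t^{7/8}\|\na^n\la(t)\|_{L^{2^*}\cap L^\infty}\ls\eta,\qquad 3d\le n\le N.\label{lahigh}
\end{gather}
\end{prop}

\begin{proof}
Put $M_0=24(2N+d)$, $\theta=1/24$, and $\JJ Z=2t\na Z-iF^\top Z$. If $M$ is large, the estimates in Lemma~\ref{local} give $|\na^n\la|\ls\eta$ for $n\le M_0$ and $t\le1$. Commute \eqref{Pn} with truncations of $\br F$ and $\br F^2$, losing one derivative each time. We obtain
\[
\|Z\|_{H^{M_0}}+\|\br x^2Z\|_{H^{M_0-2}}\ls\eta,\qquad t\le1 .
\]
The same argument shows that $\JJ Z\in C_tL^2$ on the whole interval of existence. Assume on $[1,T]$ that $U$ is a graph with $|\pa u|\le1$, that $|\na^n\la|\le1$ for $n\le2N-2$, and that
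\begin{equation}\label{bootZ}
\|Z\|_{H^{M_0}}+\|\JJ Z\|_2\le\ep t^\theta .
\end{equation}
Here the Sobolev norms are covariant.

\emph{Step 1: Decay of $Z$.} Since $\br{iZ,Z}=0$, we have
\begin{equation}\label{dia}
2t\,|\na|Z||\le|\JJ Z| .
\end{equation}
Hence $\|Z\|_{2^*}\ls\ep t^{\theta-1}$. On unit cubes $Q$ we have
\[
\|Z\|_{C^{2N}(Q)}\ls\|Z\|_{L^2(2Q)}^{1-\theta}\|Z\|_{H^{M_0}(2Q)}^\theta .
\]
This follows from integration by parts and the scalar Sobolev inequality, and uses only the slope bound. Summing in $\ell^{2^*}$ gives $\|\ZZ\|_{2^*}\ls\ep t^{2\theta-1}$.

Next, $|F^\perp|\ls t$ gives $|x||Z|\ls|\JJ Z|+t|\na Z|+t|Z|$. So the sequence $\|(t+|x|)Z\|_{L^2(Q)}$ has $\ell^{2^*}$ norm $O(\ep t^{2\theta})$. A second interpolation proves \eqref{Zdec} with $\ep$ in place of $\eta$, because $1-3\theta=7/8$.

\emph{Step 2: Decay of $\la$.} Follow a normal trajectory of $U^k_t$ from $k=0$ to $k=-\infty$. It has speed $O(\ep\mu_k^{-1})$. If it starts above $x$, then after dilation by $\mu_k$ it lies above a point within distance $1$ of $\mu_kx$. Integrating \eqref{kn} gives \eqref{laZ}. Consequently
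\begin{equation}\label{ladec}
\|\na^n\la\|_\infty\ls\ep t^{-1/2},\quad\|\na^n\la\|_{2d}\ls\ep t^{-1/4}\quad(n\le2N-2),\qquad\|\na\la\|_{2d}\ls\ep t^{-3/4}.
\end{equation}
The part $\mu\le t^{-1/2}$ of the integral \eqref{laZ} for $n=0$ is $O(\ep/|x|)$. For the other part, note that
\[
\||x|^{1/2}\mu\ZZ(\mu^2t,\mu x)\|_{2d}\ls\ep(\mu^2t)^{-3/8}.
\]
Thus $|x||\la|^2\le C\ep^2|x|^{-1}+h$ with $\|h\|_d\ls\ep^2$.

The tangent plane turns with speed at most $C\ZZ(\mu_k^2t,\cdot)$ along the trajectory. Integration over $t^{-1/2}\le\mu_k\le1$ gives $|\pa u|\ls\ep$. Also $|F|\ls|x|+\sqrt t$, by \eqref{ladec}.

\emph{Step 3: Energy bounds.} By \eqref{en} and \eqref{ladec}, $\|\na^{M_0}\la\|_2\ls\eta t^{C\ep^2}$. Hamilton's inequality gives
\[
\tfrac d{dt}\|\na^{M_0}Z\|_2\ls\|\la\|_\infty^2\|\na^{M_0}Z\|_2+\|\la\|_\infty\|Z\|_\infty\|\na^{M_0}\la\|_2 .
\]
With the $L^2$ estimate for $Z$, this yields $\|Z\|_{H^{M_0}}\ls\eta t^{C\ep^2}$.

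For $\JJ Z$ we use the identities
\[
\na F^\top=g+\br{F^\perp,\la},\qquad \na_tF^\top=\br{F^\perp,i\na H},\qquad \na F^\perp=-\la(F^\top,\cdot).
\]
The first one gives
\[
\PP\JJ Z=\JJ\PP Z+2t[\PP,\na]Z-2\br{F^\perp,\la}\cdot\na Z-i(\na_tF^\top)Z-(\Delta F^\top)Z .
\]
Substitute $2t\na Z=\JJ Z+iF^\top Z$, $F^\perp=2tiH-Z$ and $\la(F^\top,\cdot)=\na Z-2ti\na H$. We find
\[
|\PP\JJ Z|\ls\ep^2t^{-1}|\JJ Z|+\Theta|Z|,\qquad
\Theta=|F||\la|^2+(t|\la|+|Z|)(|\na\la|+t^{-1}|\na Z|).
\]
By Steps 1 and 2, $\Theta\le C\ep^2|x|^{-1}+h$ with $\|h\|_d\ls\ep^2$. The Hardy and Sobolev inequalities and \eqref{dia} give $\|\Theta Z\|_2\ls\ep^2t^{-1}\|\JJ Z\|_2$. Hence $\|\JJ Z\|_2\ls\eta t^{C\ep^2}$.

All the assumptions have been improved, so $U$ is global. Steps 1 and 2 now hold with $\eta$ in place of $\ep$. For $d\le n\le N$, \eqref{laZ} gives the decay in \eqref{lahigh}. If $3d\le n\le N$, estimate the largest derivative in \eqref{Pn} in $L^{2^*}$ and the other two factors in $L^{2d}$. The result is $O(\eta^3\br t^{-11/8})$, which is integrable. This proves the $L^2$ bound.
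\end{proof}

Write $U^k_t$ as the graph of $u^k$. At $t=1$, \eqref{Zdec} gives $|\pa^n\pa_ku^k|\ls\eta\mu_k^{n-11/4}$ for $n\le3$ and $k\ge0$. So $U^k_1$ converges in $C^{2,1/2}_{\rm loc}$ to a graph $S$ with $2iH=F^\perp$. This is an elliptic system, so $S$ is smooth, and $\sqrt t\,S$ solves SMCF. Integrating in $k$ at time $t\ge1$ gives
\begin{equation}\label{US}
\operatorname{dist}(U_t,\sqrt t\,S)\ls\eta t^{-7/8}.
\end{equation}
Since $|u^k(t)-u^k(0)|\ls\eta\sqrt t$, the graph $\sqrt t\,S$ lies within $C\eta\sqrt t$ of the cone.

\section{The gauge choice and the bootstrap proposition}\label{s:gauge}

\subsection{The family of solutions}
Let $P_{\le k}$ be the dilates of a smooth multiplier, equal to $1$ for $|\xi|\le\mu_k$ and to $0$ for $|\xi|\ge2\mu_k$. For $l\in\mathbb Z$ let $P_l=P_{\le l}-P_{\le l-1}$. For $k\le0$ put $\Sigma^k=U^k$. For $k\ge0$ let $\Sigma^k$ be the solution with data
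\[
F_0^k=(x,u_0)+\min(k,1)P_{\le k}f .
\]
For $k\ge1$, the mean square of $\pa F_0-\pa F_0^k(x)$ on $B(x,\mu_k^{-1})$ is $O(\eta^2)$ by Bernstein's inequality. Thus $\pa F_0^k(x)$ lies within $C\eta$ of a value of $\pa F_0$, and the metrics of all the $F_0^k$ are uniformly equivalent to $I_d$.

Let $\phi^k$ be the normal velocity in $k$, and normalize
\[
\phi^k_n=\mu_k^{1-n}\na^n\phi^k,\qquad\la^k_n=\mu_k^{-1-n}\na^n\la^k,\qquad
\Phi^k=\sum_{n\le N}|\phi_n^k|+\sum_{3d\le n\le N}|\la_n^k| .
\]
Define the frequency envelope by $c_k=\ep$ for $k\le0$, and for $k>0$ by
\[
c_k=\mu_k^{-2}\Big(\ep+\ep^{-1}\big\|1_{|\xi|\le2\mu_k}\br\xi^{d/2+3}\hat f\big\|_2\Big),\qquad\gamma_k=c_k\mu_k^{-d/2}.
\]
Then $c_k\ls\ep$, $\sum_{j\ge1}c_j^2\ls\ep^2$, and $c_{k'}\le e^{2(k-k')}c_k$ for $0<k'\le k$. The Bernstein and Moser inequalities give
\begin{equation}\label{init}
\|\Phi^k(0)\|_2\ls\ep\gamma_k,\qquad k>0 .
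\end{equation}

Fix an integer $K\ge1$ and an interval $[0,T]$ on which all $\Sigma^k$, $k\le K$, exist. Space-time norms are taken over this interval.

\subsection{Coordinates and frames}
Put
\[
\kappa(t)=-\tfrac12\log(1+t),\qquad\nu_k(t)=\min\big(\mu_k,(1+t)^{-1/2}\big).
\]
For $k\le\kappa(t)$, let $X:\Sigma^k_t\to\R^d$ be the graph coordinate, and let $m$ be the normalized normal projection of the vector $e_{d+1}$. For $k\ge\kappa(t)$, extend them by $D_kX=0$ and $\na_km=0$. From now on all fields are functions of $(t,x)$ with $x=X$. The frame $m$ identifies normal fields with complex functions, on which
\[
\PP=\pa_t+V\cdot\pa+iB-i\Delta_{g,A},\qquad V=D_tX,\quad A=\br{\na m,im},\quad B=\br{\na_tm,im}.
\]

We introduce pointwise majorants. For $0<k\le K$ let
\[
p_k(t,x)=\sup_y\br{\mu_k(x-y)}^{-d}\sum_{n\le N/2+2}|\phi_n^k(t,y)| .
\]
For integers $j$ let
\[
b_j=\ep(1+\mu_j^2t+\mu_j|x|)^{-7/8}\quad(j\le0),\qquad b_j=\int_{j-1}^jp_k\,dk\quad(1\le j\le K),
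\]
and $b_j=0$ for $j>K$. These functions vary slowly: $b_j(y)\ls\br{\mu_j(x-y)}^db_j(x)$. Finally, put
\[
\La_k=\sum_{j\le\lceil k\rceil}\mu_jb_j,\qquad\La=\La_K,\qquad\omega_k(x)=\mu_k^d\br{\mu_kx}^{-2d}.
\]

\begin{prop}[Bootstrap proposition]\label{boot}
Assume that for all $0<k\le K$,
\begin{equation}\label{H}
\|\Phi^k\|_{L^\infty L^2}+\ep^{-1}\|(\La_k+\mu_kp_k)\Phi^k\|_{L^2L^2}\le\gamma_k .
\end{equation}
Then the same bound holds with $C\ep\gamma_k$ on the right, where $C$ is independent of $K$ and $T$.
\end{prop}

We assume \eqref{H} until this proposition is proved in Section~\ref{s:end}.

\subsection{Bounds for the coefficients}
For a vector $\xi$ at $x$, let $\xi_{\rm ang}$ be its Euclidean component orthogonal to $x$. Set
\[
Q_\nu(\xi)=\nu\br{\nu x}^{-1}|\xi_{\rm ang}|^2+\nu\br{\nu x}^{-3/2}|\xi|^2,\qquad
\KK_n=\sum_{j\le\lceil k\rceil,\ \mu_j\ge\nu_k}\mu_j^nb_j^2 .
\]

\begin{lemma}\label{coef}
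For $k\le K$ we have $|g^k-I_d|\ls\ep^2$, and
\begin{gather}
p_k^2\ls\omega_k*\sum_{n\le N/2+d+2}|\phi^k_n|^2\quad(k>0),\qquad
\|b_j\|_{L^\infty L^q}\ls c_j\mu_j^{-d/q}\quad(q\ge\tfrac{6d}5),\label{pb}\\
|\na^n\la^k|\ls\sum_{j\le\lceil k\rceil}\mu_j^{n+1}b_j\qquad(n\le N/2).\label{lab}
\end{gather}
For $j\ge1$, the second bound in \eqref{pb} holds for all $q\ge2$. If $\delta$ denotes the difference between two values of $k$ in $[j-1,j]$, then for $n\le N/2-3$,
\begin{equation}\label{inc}
\mu_j|\pa^n\delta g|+|\pa^n\delta A|+|\pa^n\delta V|\ls\mu_j^n\La_jb_j,\qquad|\delta B|\ls\mu_j\La_jb_j .
\end{equation}
On $\Sigma^k$, for $n\le N/2-5$,
\begin{gather}
|\pa g|+|A|+|V|\ls\sum_{j\le\lceil k\rceil}\mu_jb_j^2\ls\min(\KK_1+\ep^2\nu_k,\ \ep\La_k),\label{first}\\
|\pa^{n+2}g|+|\pa^{n+1}A|+|\pa^{n+1}V|\ls\mu_k^n\La_k^2,\label{second}\\
\La_k^2\ls(\KK_1\KK_3)^{1/2},\qquad\La_k^3\ls\ep\KK_3,\qquad
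\sum_{j\le\lceil k\rceil,\ \mu_j\ge\nu_k}\|b_j(t)\|_\infty^2\ls\ep^2,\label{carl}\\
|\Gamma(\xi,\xi)|+\KK_1|\xi|^2\ls\ep^2Q_{\nu_k}(\xi)+\sum_{1\le j\le\lceil k\rceil}\mu_jb_j^2|\xi|^2,\label{null}
\end{gather}
where $\Gamma$ denotes the Christoffel symbols.
\end{lemma}

\begin{proof}
We argue by continuity in $k$, assuming $|g-I_d|\le\frac12$ and $|\la_n^k|\le1$ for $n\le N/2$. The Kato and Sobolev inequalities give the first bound in \eqref{pb}, and \eqref{H} then gives the second.

For $\kappa\le k\le0$, the coordinate $X$ differs from the graph coordinate by $O(\eta\sqrt{1+t})$. Hence \eqref{Zdec} gives $|\phi_n^k|\ls b_{\lceil k\rceil}$ for all $k\le0$. In this range we write $p_k=b_{\lceil k\rceil}$. Now \eqref{lab} follows from \eqref{laZ} for $k\le\kappa$, and from \eqref{kn} for $k\ge\kappa$.

From the definition of $b_j$,
\[
\mu_jb_j^2\ls\ep^2\nu_k(\nu_k/\mu_j)^{3/4}\br{\nu_kx}^{-7/4},\qquad\|b_j(t)\|_\infty\ls\ep(\nu_k/\mu_j)^{7/4}
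\]
for the indices $j\le0$ in $\KK_1$. This proves the last bound in \eqref{carl} and the bound for $\KK_1$ in \eqref{null}. The terms of $\La_k$ with $\mu_j<\nu_k$ are dominated by a geometric series and can be omitted. Splitting the remaining sum at any frequency $s>0$ gives
\[
\La_k\ls\min\big(\ep s,(s\KK_1)^{1/2}\big)+(\KK_3/s)^{1/2}.
\]
Optimizing in $s$ proves the rest of \eqref{carl}.

For $k\ge\kappa$, equations \eqref{var} and \eqref{lin} give
\[
\pa_kg=-2\br{\phi,\la},\quad\pa_kA=\la*\na\phi,\quad\pa_kV=[D_k,D_t]X,\quad
\pa_kB=\na\phi*\na\la+A([D_k,D_t]).
\]
These imply \eqref{inc}, by \eqref{lab} and induction on $n$; at each order Gronwall's inequality first gives $|\pa^ng|\ls\mu_k^n$.

For $k\le\kappa$, the coefficients are smooth expressions in the derivatives of $u^k$, and
\[
|\pa^n\pa_ku^k|\ls\eta\mu_k^{n-1}\br{\mu_kx}^{-2}\ls\mu_k^{n-1}b_{\lceil k\rceil}^2 .
\]
This again gives \eqref{inc}. At $k=\kappa(t)$ the fields $X$ and $m$ are continuous, hence so are their derivatives along $D_t+\kappa'D_k$. Thus $V$ and $B$ jump by $\kappa'$ times the one-sided values of $D_kX$ and $\br{\na_km,im}$. Since $|\kappa'|\le e^{2\kappa}$, the last display shows that these jumps also obey \eqref{inc}.

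Summing \eqref{inc} from $j=-\infty$ gives \eqref{first} and \eqref{second}. Summing from $\mu_j=\nu_k$, and using \eqref{carl} and Young's inequality for sequences, gives $|g-I_d|\ls\ep^2$. Since \eqref{lab} gives $|\la_n^k|\ls\ep$, the continuity argument closes.

The same summation shows that $\Gamma$ differs by $O(\KK_1)$ from the Christoffel symbols of the graph $\Sigma^{\log\nu_k}_t$. This graph is a dilate of $U$ at a time $\tau\le1$. On that slice, $|\pa^2u|+|\pa\pa_tu|\ls\eta\br x^{-1}$ by \eqref{laZ}. Differentiating
\[
\pa_ku^k|_{k=0}=2\tau\pa_tu+x\cdot\pa u-u
\]
also gives $|x^\alpha\pa^2_{\alpha\beta}u|\ls\eta\br x^{-1}$. Hence $|\pa^2u(\xi,\xi)|\ls\eta Q_1(\xi)$, and rescaling proves \eqref{null}.
\end{proof}

In each term of \eqref{Pn} of order at most $N$, at most one factor has order greater than $N/2$. Therefore
\begin{equation}\label{src}
|\PP\psi|\ls\La_k(\La_k+\mu_kp_k)\Phi^k
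\quad\text{for }\psi=\phi^k_n\ (n\le N)\text{ and }\psi=\la_n^k\ (N-2\le n\le N).
\end{equation}
In the second case we used that the largest index is at least $3d$. By \eqref{H},
\begin{equation}\label{src2}
\iint|\PP\psi|\,\Phi^k\ls\ep^2\gamma_k^2 .
\end{equation}

\section{Morawetz estimates}\label{s:mor}

Let $l\in\R$ and $\mu=\mu_l$. A \emph{field of frequency $\mu$} is a normal-valued tensor $\psi\in C_tH^\infty$ on some $\Sigma^k$, $k\le\min(l,K)$, together with a decomposition
\[
\PP\psi=G_1+G_2+G_3,\qquad G_3=\dv\hh,\qquad|G_3|+\mu|\hh|\le\sum_{j\le l}\mu_jb_jq_j .
\]
No Fourier support condition is intended. Unless otherwise stated, $G_2=G_3=0$. Put
\begin{align*}
E(\psi)={}&\sup_t\big(\|\psi\|_2^2+\mu^{-2}\|\na\psi\|_2^2\big)+\iint|G_1|\big(|\psi|+\mu^{-1}|\na\psi|\big)\\
&+\iint\big(|G_2|+\mu^{-1}|\na G_2|\big)|\psi|+\ep^2\Big(\sum_{j\le l}(\mu_j/\mu)^{1/2}\|q_j\|_{L^2L^2}\Big)^2 .
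\end{align*}
By \eqref{H} and \eqref{src2}, the fields $\phi_n^k$ with $k>0$ and $n\le N-1$, taken at frequency $\mu_k$, satisfy $E(\phi^k_n)\ls\gamma_k^2$.

\begin{prop}\label{mor}
Let $j\le l+1$. Let $w=b_j$ with $j\in\mathbb Z$, or $w=p_j$ with $0<j\le K$. Every field of frequency $\mu=\mu_l$ satisfies
\begin{gather}
\iint w^2\big(\mu_j|\na\psi|^2+\mu_j^3|\psi|^2\big)\ls c_j^2\mu E(\psi),\label{bil}\\
\|\omega_l*|\psi|^2\|_{L^2L^2}\ls\mu^{d/2-1}E(\psi).\label{L4}
\end{gather}
\end{prop}

\begin{proof}
In $Q_\nu(\na\psi)$ and $\Gamma(\na\psi,\na\psi)$ we raise the derivative index with $g$ and sum over components. Let $R=R(\psi)$ be the least number such that
\begin{itemize}
\item $\mu E(\psi)\le R$;
\item $\iint Q_{\nu_j}(\na\psi)\le R$ for all real $j\le l+1$;
\item the left side of \eqref{bil} is at most $c_j^2R$ for all the indicated weights.
\end{itemize}
It is finite because $T<\infty$. Put
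\[
\RR(\psi)=\ep^2R+(\mu E(\psi)R)^{1/2}.
\]
For $n>2$ and $j\le l+1$ we have $\int_0^\infty\nu_j^n\,dt\ls\mu^{n-2}$. For $j\le0$ we have $\int_0^\infty\mu_j^3\|b_j\|_\infty^2\,dt\ls\ep^2\mu_j$. Together with \eqref{carl} and \eqref{null}, these give
\begin{equation}\label{err}
\iint|\Gamma(\na\psi,\na\psi)|+\La_k^2|\psi||\na\psi|+(\KK_3+\La_k^3+\ep^2\nu_k^3)|\psi|^2\ls\ep^2R .
\end{equation}

\emph{Step 1: The momentum identity.} Let $\mathcal M=\br{\na\psi,i\psi}$ and $G=\PP\psi$. By \eqref{comm},
\begin{align*}
\na_t\mathcal M_\alpha={}&\tfrac12\na_\alpha\Delta|\psi|^2-2\na^\beta\br{\na_\alpha\psi,\na_\beta\psi}+\na_\alpha\br{G,i\psi}+2\br{\na_\alpha\psi,iG}\\
&+\la*\la*\psi*\na\psi+\na(\la*\la*\psi*\psi).
\end{align*}
For a real weight $W$ it follows that
\begin{equation}\label{id}
\begin{aligned}
\frac d{dt}\int\na W\cdot\mathcal M={}&\int2\na^2W(\na\psi,\na\psi)-\tfrac12\Delta^2W|\psi|^2+\na D_tW\cdot\mathcal M\\
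&+\int2\na W\cdot\br{\na\psi,iG}-\Delta W\br{G,i\psi}\\
&+O\Big(\int|\la|^2\big(|\na W||\psi||\na\psi|+|\na^2W||\psi|^2\big)\Big).
\end{aligned}
\end{equation}
Our weights are functions of $X$. We use $\na^2X=-\Gamma$ and $|\na^3X|\ls\La_k^2$. The part $\pa W\cdot\Delta^2X$ of $\Delta^2W$ is always integrated by parts once. It then contributes at most
\begin{equation}\label{ibp}
C\int\La_k^2\big(|\pa W||\psi||\na\psi|+|\pa^2W||\psi|^2\big).
\end{equation}

\emph{Step 2: The one-particle estimate.} Take $\nu=\nu_j(t)$ and
\[
W=\nu^{-1}\big(\br{\nu x}-\br{\nu x}^{1/2}\big).
\]
Then $\pa^2W(\xi,\xi)\gtrsim Q_\nu(\xi)$ and $|\pa^nW|\ls\nu^{n-1}$ for $n\ge1$. Since $|\nu'|\le\nu^3$, we also have $|\pa\pa_tW|\ls\nu^2\br{\nu x}^{-1/2}$. For small $\delta>0$, Young's inequality gives
\[
\nu^2\br{\nu x}^{-1/2}|\psi||\na\psi|\le\delta Q_\nu(\na\psi)+C_\delta\nu^{5/2}\mu^{1/2}\big(|\psi|^2+\mu^{-2}|\na\psi|^2\big).
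\]
The last term has integral $O(\mu E)$.

The advection part of $\na D_tW\cdot\mathcal M$ is $\pa^2W(V,\mathcal M)+O(\La_k^2|\psi||\na\psi|)$. Cauchy--Schwarz for the positive form $\pa^2W$ absorbs its first term, at the cost of $C\nu\La_k^2|\psi|^2$. All the terms without derivatives of $\psi$ are now $O((\nu^3+\La_k^3)|\psi|^2)$. The other geometric errors are covered by \eqref{err}.

The boundary terms and $G_1$ contribute $O(\mu E)$. So does $G_2$, after integrating by parts in its first occurrence in \eqref{id}. For $G_3$ we use
\begin{equation}\label{split}
\mu_{j'}b_{j'}^2s^2\ls\mu_{j'}^3b_{j'}^2+\ep^2\mu_{j'}s^21_{\mu_{j'}\le s},\qquad s\ge0,
\end{equation}
with $s=\nu+\La_k$. By Cauchy--Schwarz its contribution is at most
\[
C\sum_{j'}\mu_{j'}^{1/2}\|q_{j'}\|_{L^2L^2}\,\ep R^{1/2}\ls(\mu ER)^{1/2}.
\]
We have proved
\begin{equation}\label{one}
\iint Q_{\nu_j}(\na\psi)\ls\RR(\psi).
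\end{equation}
For integers $j\le0$ we have $\mu_jb_j^2\ls\ep^2\nu_j\br{\nu_jx}^{-3/2}$. So for these weights the left side of \eqref{bil} is $O(\ep^2\RR(\psi))$.

\emph{Step 3: The interaction kernel.} Let $a(z)=(r^2+|z|^2)^{1/2}$. Then $\pa^2a\ge r^2a^{-3}I_d$. With the Euclidean Laplacian,
\[
-\Delta^2a=(d-1)(d-3)a^{-3}+6(d-3)r^2a^{-5}+15r^4a^{-7}>0 .
\]
Writing $a=c\int_0^\infty(1-e^{-\tau a^2})\tau^{-3/2}d\tau$, we see that $-\hat a>0$ away from the origin, and that $-|\xi|^4\hat a\gtrsim|\xi|^{3-d}$ for $|\xi|\le r^{-1}$. Define
\[
\|\rho\|_{(r)}^2=-\iint\Delta^2a(x-y)\rho(x)\rho(y)\,dx\,dy .
\]
The kernel is positive, so $\|h\rho\|_{(r)}\le\|h\|_\infty\|\rho\|_{(r)}$ for $\rho\ge0$. Plancherel's theorem gives
\begin{equation}\label{four}
\Big|\iint\pa^4a(x-y)\rho(x)\rho'(y)\Big|\le\|\rho\|_{(r)}\|\rho'\|_{(r)} .
\end{equation}
Majorizing a ball of radius $s\ge r$ by a function with Fourier support in $|\xi|\le s^{-1}$ gives, for $\rho,\rho'\ge0$,
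\[
\iint_{|x-y|\le s}\rho(x)\rho'(y)\ls s^3\|\rho\|_{(r)}\|\rho'\|_{(r)}.
\]
By dyadic summation, for every $\beta>0$,
\begin{equation}\label{ker}
\iint\big(\beta a^{-2}1_{\beta a\le1}+ra^{-4}\big)\rho(x)\rho'(y)\ls\|\rho\|_{(r)}\|\rho'\|_{(r)} .
\end{equation}

\emph{Step 4: The two-particle estimate.} Let $\chi$ be a field of frequency $\mu'\le e\mu$ on $\Sigma^{k'}$, and let $r\ge(e\mu')^{-1}$. We assume that either $\chi=\psi$ and $\mu'=\mu$, or $\chi$ has only a source of type $G_1$. Let $\rho,\rho'$ be the densities of $|\psi|^2d\mathrm{vol}$ and $|\chi|^2d\mathrm{vol}$ in the coordinates, and put
\[
\mathcal E=E(\chi)\RR(\psi)+E(\psi)\RR(\chi),\qquad\mathcal I=\int\|\rho\|_{(r)}\|\rho'\|_{(r)}\,dt .
\]
Apply \eqref{id} to the complex tensor product $\psi\otimes\chi$ on $\Sigma^k\times\Sigma^{k'}$, with $W=a(x-y)$. The curvature errors separate into those of the two factors. The principal terms are
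\[
2\pa^2a(\Xi,\Xi),\qquad\Xi^\alpha=\na^\alpha\psi\otimes\chi-\psi\otimes\na^\alpha\chi,
\]
and
\begin{equation}\label{bilap}
-\tfrac12\mathfrak g^{\alpha\beta}\mathfrak g^{\gamma\delta}\pa^4_{\alpha\beta\gamma\delta}a\,\rho\rho',\qquad\mathfrak g=(g^k)^{-1}(x)+(g^{k'})^{-1}(y).
\end{equation}
We list the errors belonging to $\psi$; those belonging to $\chi$ are symmetric.

The advection term $\pa^2a\big(V(x)-V'(y),\br{\Xi,i\psi\otimes\chi}\big)$ is absorbed as in Step 2. The terms containing $\na\psi$ which remain are bounded using \eqref{err}. Taking account of \eqref{ibp}, the terms of order zero are bounded by $\rho\rho'$ times
\[
|\Gamma|a^{-2}+\La_k^2a^{-1}+\La_k^3\ls(\KK_1+\ep^2\nu_k)a^{-2}+\KK_3 .
\]
For each $j$ in $\KK_1$ we have
\[
\mu_jb_j^2a^{-2}\le\mu_j^3b_j^2+\|b_j(t)\|_\infty^2\,\mu_ja^{-2}1_{\mu_ja\le1},
\]
and we treat $\ep^2\nu_ka^{-2}$ in the same way. By \eqref{carl}, \eqref{err} and \eqref{ker}, these errors total $O(\mathcal E+\ep^2\mathcal I)$. The boundary terms are $O(\mathcal E)$.

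The source $G$ of $\psi$ contributes
\[
\iiint\big(2\na_xW\cdot\br{\na\psi,iG}-\Delta_xW\br{G,i\psi}\big)|\chi|^2+2\br{G,\psi}\,\na_yW\cdot\br{\na\chi,i\chi}.
\]
For $G_1$ and $G_2$ this is $O(\mu E(\psi)E(\chi))$, as in Step 2. For $G_3=\dv\hh$, integrate the last term by parts in $x$. The whole contribution of $G_3$ is then at most
\[
C\sum_j\iiint\mu_jb_jq_j\big(|\na\psi|+(a^{-1}+\La_k)|\psi|\big)\,|\chi|\big(|\chi|+\mu^{-1}|\na\chi|\big).
\]
By Cauchy--Schwarz, \eqref{split} with $s=a^{-1}$ and $s=\La_k$, and \eqref{ker}, this is bounded by
\[
C\big(\mu E(\psi)E(\chi)\big)^{1/2}\big(E(\chi)R(\psi)+\mathcal I\big)^{1/2}\ls\mathcal E+(\mathcal E\mathcal I)^{1/2}.
\]

First take $\chi=\psi$. Expand \eqref{bilap} about $\mathfrak g=2I_d$. By \eqref{four}, its integral is at least $(2-C\ep^2)\mathcal I$. Therefore
\begin{equation}\label{self}
\int\|\rho\|_{(r)}^2\,dt\ls E(\psi)\RR(\psi).
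\end{equation}
For general $\chi$, \eqref{self} for both fields gives $\mathcal I\ls\mathcal E$. The integral of \eqref{bilap} is $O(\mathcal I)$ by \eqref{four}. We conclude that
\begin{equation}\label{two}
\iiint r^2a^{-3}|\Xi|^2+ra^{-4}\rho\rho'\ls\mathcal E .
\end{equation}

\emph{Step 5: Conclusion.} Let
\[
\mathcal Q=\sup_{0<j\le K,\ n\le N-1}\frac{R(\phi_n^j)}{\mu_j\gamma_j^2}<\infty .
\]
Then $\RR(\phi^j_n)\ls(\ep^2\mathcal Q+\mathcal Q^{1/2})\mu_j\gamma_j^2$. Apply \eqref{two} with $r=\mu_j^{-1}$ and $\chi=\phi_n^j$, for $n\le N/2+d+3\le N-1$. Since
\[
|\na\psi||\phi_n^j|\ls|\Xi|+\mu_j|\psi||\phi_{n+1}^j|,
\]
the first bound in \eqref{pb} gives
\[
\iint p_j^2\big(\mu_j|\na\psi|^2+\mu_j^3|\psi|^2\big)\ls c_j^2\big(\RR(\psi)+(\ep^2\mathcal Q+\mathcal Q^{1/2})\mu E(\psi)\big).
\]
The same bound holds for $b_j$, $j\ge1$, by integration. Combining this with Step 2 and absorbing $\RR(\psi)$, we obtain
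\[
R(\psi)\ls(1+\ep^2\mathcal Q+\mathcal Q^{1/2})\mu E(\psi).
\]
Taking $\psi=\phi_n^j$ shows that $\mathcal Q\ls1$. Hence $R(\psi)\ls\mu E(\psi)$ for every field, which is \eqref{bil}. Finally, \eqref{L4} follows from \eqref{self} and \eqref{ker} with $r=\mu^{-1}$.
\end{proof}

Summing \eqref{bil} in $j$ gives
\begin{equation}\label{Lagrad}
\|(\La_l+\mu p_l)\na\psi\|_{L^2L^2}\ls\ep\mu E(\psi)^{1/2},
\end{equation}
where $p_l$ is omitted unless $0<l\le K$. We also need a bound for weights of higher frequency:
\begin{equation}\label{rev}
\|\mu_jb_j\,(\omega_l*|\psi|)\|_{L^2L^2}\ls\ep(\mu/\mu_j)^{1/4}E(\psi)^{1/2},\qquad j>l .
\end{equation}
For $j\le0$, use $\|b_j\|_{L^2L^{4d}}\ls\ep\mu_j^{-5/4}$ and Young's convolution inequality. For $j\ge1$, \eqref{pb} and \eqref{L4} give
\begin{equation}\label{p4}
\|p_j\|_{L^4L^4}+\|b_j\|_{L^4L^4}\ls\ep\mu_j^{-(d+2)/4},\qquad\|\omega_l*|\psi|\|_{L^4L^4}\ls\mu^{(d-2)/4}E(\psi)^{1/2}.
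\end{equation}
H\"older's inequality then gives \eqref{rev}, since $d\ge3$.

\section{Energy estimates for the linearized equation}\label{s:lin}

\begin{prop}\label{linear}
Let $0\le k\le K$ and $\tau\in[0,T]$. Every solution $\phi\in C_tL^2$ of $\LL\phi=0$ on $\Sigma^k$ satisfies
\[
\|\phi\|_{L^\infty L^2}+\ep^{-1}\|\La\phi\|_{L^2L^2}\ls\|\phi(\tau)\|_2 .
\]
\end{prop}

\begin{proof}
We regard normal fields as complex functions. Space-time norms without a subscript are $L^2L^2$ norms. Put $\sigma=1/5$, $\mathcal X=\dot B^\sigma_{2,1}$, and
\[
\|G\|_{\mathcal G}=\inf\Big\{\sum_{j\le K}\mu_j^\sigma\|q_j\|:\ |G|\le\sum_{j\le K}\mu_jb_jq_j\Big\}.
\]
We first prove that the solution of $\LL\phi=G$, $\phi(\tau)=\phi_\tau$, satisfies
\begin{equation}\label{besov}
\|\phi\|_{L^\infty\mathcal X}+\ep^{-1}\sum_j\mu_j^\sigma\|\mu_jb_j\phi\|\ls\mathcal N:=\|\phi_\tau\|_{\mathcal X}+\ep\|G\|_{\mathcal G}.
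\end{equation}

By \eqref{pb}, at each time $\sum_j\mu_jb_j^2\le C\ep^2|x|^{-1}+h$ with $\|h\|_d\ls\ep^2$. By \eqref{first} and the Hardy and Sobolev inequalities, $\|\na\phi\|_2\approx\|\pa\phi\|_2$. For the same reason, multiplication by $(\det g)^{\pm1/2}$ is uniformly bounded on $L^2$ and $\dot H^1$, hence on $\mathcal X$.

Since $\la*\na\la\in L^d$, ordinary energy estimates bound the linearized flow on $L^2$ and $\dot H^1$, with constants depending on $T$ and $K$. Also $\mathcal G\subset L^2L^2$. So the solution is well defined, and depends continuously on $(\phi_\tau,G)\in\mathcal X\times\mathcal G$ in $C_t(\mathcal X+L^2)$.

\emph{Step 1: One frequency.} Choose nearly optimal $q_j$. Fix $l\in\mathbb Z$ and write $\mu=\mu_l$. Let $\Delta_0$ be the flat Laplacian. On $\Sigma^{\min(l,k)}$, with its operator $\PP_l$, solve for a normal-valued vector field $Y$:
\[
\PP_lY^\alpha=\na_\beta\hh^{\alpha\beta},\qquad\hh^{\alpha\beta}=\delta^{\alpha\beta}\Delta_0^{-1}P_lG,\qquad Y^\alpha(\tau)=\pa_\alpha\Delta_0^{-1}P_l\phi_\tau .
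\]
Put $\psi_n=\mu^{1-n}\na^nY$ and $N_0=d+4$, and define
\[
\alpha_l=\|P_l\phi_\tau\|_2+\ep\sum_je^{-|j-l|/4}\|q_j\| .
\]
Since $\sigma<1/4$, we have $\sum_l\mu_l^\sigma\alpha_l\ls\mathcal N$.

Split $G$ into the parts corresponding to $j\le l$ and $j>l$, and split $\hh=\hh^{\rm lo}+\hh^{\rm hi}$ accordingly. By Lemma~\ref{coef} and the slow variation of $b_j$, for $n\le N_0+3$,
\[
\mu^{2-n}|\na^n\hh^{\rm lo}|\ls\sum_{j\le l}\mu_jb_j(\omega_l*q_j),\qquad
\mu^{2-n}|\na^n\hh^{\rm hi}|\ls\sum_{j>l}\omega_l*(\mu_jb_jq_j).
\]
The source of $\psi_n$ is $\mu^{1-n}\na^n\dv\hh+C_n$. Here $C_0=0$, and \eqref{comm} and \eqref{lab} give
\[
|C_n|\ls\La_l^2\sum_{1\le n'\le n}|\psi_{n'}|+\La_l\La_l'|\psi_0|,\qquad\La_l'=\mu^{-1}\sum_{j\le l}\mu_j^2b_j .
\]
Regard $\psi_n$ as a field of frequency $\mu$. Put the contribution of $\hh^{\rm hi}$ in $G_2$. Put that of $\hh^{\rm lo}$ in $G_3$ if $n=0$, and in $G_1$ otherwise. Put $C_n$ in $G_1$.

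Let $D^2=\sum_{n\le N_0}E(\psi_n)$. Proposition~\ref{mor} gives
\begin{equation}\label{low}
\|\mu_jb_j\psi_n\|\ls\ep(\mu_j/\mu)^{1/2}D\quad(j\le l,\ 1\le n\le N_0+1),\qquad\|\La_l'\psi_0\|\ls\ep D .
\end{equation}
We now bound $D$, using the $L^2$ energy identity for each $\psi_n$ with $n\le N_0+1$.
\begin{itemize}
\item By \eqref{low}, the commutators contribute $O(\ep^2D^2)$ to these identities and to $E$.
\item For $n\ge1$ the low source contributes $O(\alpha_lD)$, again by \eqref{low}. For $n=0$, integration by parts replaces $\psi_0$ by $\psi_1$ and gives the same bound. The $G_3$ term of $E(\psi_0)$ is $O(\alpha_l^2)$.
\item The high source contributes $O(\alpha_lD)$ by \eqref{rev}. For $n=N_0+1$ we first integrate by parts, replacing $\psi_{N_0+1}$ by $\psi_{N_0}$.
\end{itemize}
Thus $D^2\ls\alpha_l^2+\alpha_lD+\ep^2D^2$, and $D\ls\alpha_l$.

Let $\zeta_l=\dv Y$ and $\zeta_l^*=|\psi_1|+|\psi_2|+|\psi_3|$. Sobolev embedding gives $\zeta_l^*\ls\omega_l*\sum_{n\le N_0}|\psi_n|$. By \eqref{low} and \eqref{rev},
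\begin{equation}\label{zl}
\|\zeta_l\|_{L^\infty\mathcal X}\ls\mu^\sigma\alpha_l,\qquad\|\mu_jb_j\zeta_l^*\|\ls\ep e^{-|j-l|/4}\alpha_l\quad\text{for all }j .
\end{equation}
The first bound follows by interpolating the $L^2$ and $\dot H^1$ bounds.

\emph{Step 2: The errors.} By \eqref{inc}, $|(\LL-\PP_l)\zeta_l|\ls\La^2\zeta_l^*$. Use \eqref{comm} to commute $\PP_l$ with the divergence, and \eqref{first}, \eqref{second} to compare $\na_\alpha\na_\beta\hh^{\alpha\beta}$ with $P_lG$. We get
\[
|\LL\zeta_l-P_lG|\ls\La^2\zeta_l^*+\La_l\La_l'|\psi_0|+\ep\mu^{-1}\La_l(\omega_l*|G|).
\]
For the first term, write $\La^2\le2\sum_{j'\le j}(\mu_{j'}b_{j'})(\mu_jb_j)$ and use $\mu_{j'}b_{j'}$ as the weight in $\mathcal G$. Its norm is at most
\[
C\sum_j\mu_j^\sigma\|\mu_jb_j\zeta_l^*\|\ls\ep\mu^\sigma\alpha_l .
\]
The second term has the same bound, by \eqref{low}. By \eqref{pb} with $q=\infty$ and $q=6d/5$, the third has norm at most
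\[
C\ep^2\mu^{\sigma-1}\sum_j\mu_j\min(1,\mu/\mu_j)^{5/6}\|q_j\| .
\]
Since $1/6<\sigma<1$, the sum of this over $l$ is $O(\ep^2\|G\|_{\mathcal G})$. Finally, \eqref{first} and \eqref{second} give
\[
\|\zeta_l(\tau)-P_l\phi_\tau\|_{\mathcal X}\ls\ep^2\mu^\sigma\|P_l\phi_\tau\|_2 .
\]

Thus $\sum_l\zeta_l$ obeys \eqref{besov}, by \eqref{zl}. Its difference from $\phi$ solves the same problem with $\mathcal N$ replaced by $O(\ep^2\mathcal N)$. We iterate. The remainders tend to zero by the continuity noted above, and \eqref{besov} follows.

\emph{Step 3: Duality.} Let $\LL\phi=0$. Put $v_l=P_l(\sqrt{\det g}\,\phi(\tau))$, and let $\phi_{(l)}$ be the solution with data $v_l/\sqrt{\det g}$. We claim that
\begin{equation}\label{off}
\|\mu_jb_j\phi_{(l)}\|\ls\ep e^{-\sigma|j-l|}\|v_l\|_2 .
\end{equation}
For $j\ge l$ this is contained in \eqref{besov}. For $j\le l$ we use the symplectic identity
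\begin{equation}\label{symp}
\frac d{dt}\int\br{i\phi,\zeta}\,d\mathrm{vol}=\int\br{i\LL\phi,\zeta}+\br{i\phi,\LL\zeta}\,d\mathrm{vol}.
\end{equation}
Solve $\LL\zeta=\mu_jb_jq$ with $\zeta(T)=0$. By \eqref{besov}, $\|\zeta(\tau)\|_{\mathcal X}\ls\ep\mu_j^\sigma\|q\|$. Pairing with $v_l$ proves \eqref{off} on $[\tau,T]$. The interval $[0,\tau]$ is treated with $\zeta(0)=0$.

In the sum
\[
\|\La\phi\|^2\le\sum_{j,j',l,l'}\iint\mu_jb_j\,\mu_{j'}b_{j'}\,|\phi_{(l)}||\phi_{(l')}|,
\]
apply Cauchy--Schwarz with both possible pairings and take the geometric mean. By \eqref{off}, each term is at most
\[
C\ep^2e^{-\frac\sigma2(|j-l|+|j'-l'|+|j-l'|+|j'-l|)}\|v_l\|_2\|v_{l'}\|_2 .
\]
Hence $\|\La\phi\|^2\ls\ep^2\sum_l\|v_l\|_2^2\ls\ep^2\|\phi(\tau)\|_2^2$. The energy bound follows from $|\frac d{dt}\|\phi\|_2^2|\ls\int\La^2|\phi|^2$.
\end{proof}

\section{Global solutions and scattering}\label{s:end}

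\subsection{Proof of the bootstrap proposition}
By \eqref{init}, \eqref{src2} and the energy identity, all the fields in \eqref{src} have $L^\infty L^2$ norm $O(\ep\gamma_k)$. Hence $E(\psi)\ls\ep^2\gamma_k^2$ for $\psi=\phi_n^k$ with $n\le N-1$, and for $\psi=\la^k_{N-2},\la^k_{N-1}$. By \eqref{Lagrad}, this gives the required improvement for $\la^k_{N-1}$ and $\la^k_N$.

For $0<k'\le k$ we may also regard $\phi_n^{k'}$ as a field of frequency $\mu_k$, which does not increase $E$. We obtain
\begin{equation}\label{phik}
\|(\La_k+\mu_kp_k)\phi_n^{k'}\|_{L^2L^2}\ls\ep^2e^{k-k'}\gamma_{k'},\qquad n\le N .
\end{equation}
For $n\ge1$ this is \eqref{Lagrad}. For $n=0$, use Proposition~\ref{linear} for the weight $\La_k$, and \eqref{bil} for the weight $p_k$. Taking $k'=k$ gives the improvement for all $\phi^k_n$.

It remains to treat $\Psi^k=\sum_{3d\le n\le N-2}|\la_n^k|$. In \eqref{kn}, every factor of order at most $N/2$ is $O(\ep)$ after normalization. Thus
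\[
\pa_k\Psi^k\le-3d\,\Psi^k+C\sum_{n\le N}|\phi_n^k|,
\]
and so
\begin{equation}\label{Psi}
\Psi^k\ls\mu_k^{-3d}\Psi^0+\int_0^ke^{-3d(k-k')}\sum_{n\le N}|\phi_n^{k'}|\,dk' .
\end{equation}
Since $\gamma_{k'}\le e^{(2+d/2)(k-k')}\gamma_k$ and $3d>3+d/2$, the integral obeys the required bounds by \eqref{phik} and the energy bounds.

For the first term, \eqref{lahigh} and interpolation give
\[
\|\Psi^0\|_2\ls\eta,\qquad\|\Psi^0\|_{2d/(d-1)}\ls\eta\br t^{-7/16},\qquad\|\Psi^0\|_\infty\ls\eta\br t^{-7/8}.
\]
Also $\|\La_0\|_{2d}\ls\ep\br t^{-1/4}$ and $\|\La-\La_0\|_2+\|\mu_kp_k\|_2\ls\ep$. Hence
\[
\|(\La+\mu_kp_k)\Psi^0\|_{L^2L^2}\ls\ep\eta .
\]
As $\gamma_k\ge\ep\mu_k^{-2-d/2}$, the first term in \eqref{Psi} is acceptable too. This proves Proposition~\ref{boot}.\qed

\subsection{Global regularity}
For fixed $K$, \eqref{H} holds for small $T$ by \eqref{init}. By Proposition~\ref{boot}, \eqref{lab} and Lemma~\ref{local}, it continues to hold for all $T$. Thus every $\Sigma^k$ is global, and all the preceding estimates hold on $[0,\infty)$.

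The improved bound and \eqref{pb} give $p_k\ls\ep c_k$. By \eqref{kn},
\[
|\la^K|\ls\eta+\int_0^\infty\mu_k\,\ep c_k\,dk\ls\eta+(\eta\|f\|_{H^{d/2+3}})^{1/2}.
\]
Here we used $\ep c_k\ls\eta\mu_k^{-2}+\min(\eta,\mu_k^{-2}\|f\|_{H^{d/2+3}})$. By Lemma~\ref{local}(a) and compactness, $\Sigma^K$ converges to a global regular solution with data $F_0$. This proves Theorem~\ref{main}(a).

In the coordinates $X$ the immersions are
\[
F^K=F^0+\int_0^K\phi^k\,dk,
\]
where $\phi^k$ is now regarded as $\R^{d+2}$-valued. By Lemma~\ref{coef} and the improved bound,
\begin{equation}\label{J}
\|\phi^k\|_2+\mu_k^{-d}\|\phi^k\|_{H^d}\ls\ep c_k\mu_k^{-d/2-1}.
\end{equation}
Since $0<d/2+1<d$, a Littlewood--Paley decomposition gives
\begin{equation}\label{tail}
\Big\|\int_{K'}^K\phi^k\,dk\Big\|_{H^{d/2+1}}\ls\ep\Big(\int_{K'}^Kc_k^2\,dk\Big)^{1/2}.
\end{equation}
Hence $F^K-F^0$ converges in $L^\infty H^{d/2+1}$, to a limit $F-F^0$ of size $O(\eta)$. At a fixed time, the changes of coordinates from $X$ to the parametrizations of Lemma~\ref{local} are uniformly bi-Lipschitz and locally bounded. A subsequence of them converges, so $F(t)$ parametrizes $\Sigma_t$. This proves the first assertion in (b).

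\subsection{Convergence to the self-similar solution}
Fix $k>0$. By \eqref{p4} and slow variation, $\phi^k$ and $\na\phi^k$ belong to $L^4L^\infty$. Their time derivatives are bounded by \eqref{Pn}, so
\begin{equation}\label{zero}
\|\phi^k(t)\|_\infty+\|\na\phi^k(t)\|_\infty\to0\qquad\text{as }t\to\infty .
\end{equation}
Since $|\phi^k|\ls\eta\mu_k^{-1}$, dominated convergence gives $\|F(t)-F^0(t)\|_\infty\to0$. With \eqref{US}, this proves the convergence in (c).

Two choices of $u_0$ with the same cone differ by an admissible $f$, after replacing $\eta$ by $C\eta$. Their profiles therefore satisfy $\sqrt t\operatorname{dist}(S,S')\to0$, so $S=S'$. This completes (c).

\subsection{Scattering}
Let $\mathcal S(t,\tau)$ be the propagator of the linearized operator $\LL^0$ on $U=\Sigma^0$. It is uniformly bounded on $L^2$ by Proposition~\ref{linear}. It is also uniformly bounded on $H^d$. To see this, put $D=\sum_{n\le d}\|\La_0\na^n\zeta\|_{L^2L^2}$ for a solution $\zeta$. By \eqref{Pn},
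\[
\|\zeta\|_{L^\infty H^d}^2+\sum_{n<d}E(\na^n\zeta)\ls\|\zeta(\tau)\|_{H^d}^2+D^2 .
\]
Proposition~\ref{linear} and \eqref{Lagrad} give $D\ls\ep(\|\zeta(\tau)\|_{H^d}+D)$, and we absorb $D$.

Regard $\phi^k$ as a complex function. By \eqref{inc}, $|\LL^0\phi^k|\le C_k\La_k^2\Phi^k$. Proposition~\ref{linear} on $\Sigma^0$ and the identity \eqref{symp} give, for $t\le\tau$,
\[
\|\phi^k(t)-\mathcal S(t,\tau)\phi^k(\tau)\|_2\le C_k\|\La_k\Phi^k\|_{L^2([t,\infty)\times\R^d)}.
\]
The right side tends to zero as $t\to\infty$. Thus $\zeta^k(t)=\lim_{\tau\to\infty}\mathcal S(t,\tau)\phi^k(\tau)$ exists in $L^2$, solves $\LL^0\zeta^k=0$, and obeys \eqref{J}.

The frames satisfy $|m^k-m^0|\ls\int_0^k|\na\phi^{k'}|\,dk'$, which tends to zero uniformly as $t\to\infty$ by \eqref{zero}. So, as $\R^{d+2}$-valued fields, $\phi^k-\zeta^k\to0$ in $L^2$. By \eqref{J} and interpolation, the convergence holds in $H^{d/2+1}$. Put $\zeta=\int_0^\infty\zeta^k\,dk$. The tails of both integrals are uniformly small by \eqref{tail}. Dominated convergence on bounded intervals of $k$ finishes the proof of (b), and of Theorem~\ref{main}.\qed

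\subsection{Rough data and the flat case}
For $f\in H^{d/2+1}$ the data $F_0^k$ are still regular, and every estimate above except \eqref{curv} remains valid. By \eqref{tail}, $F^K$ converges in $C_tH^2_{\rm loc}$, with bounded gradients and metrics close to $I_d$. By \eqref{inc} and \eqref{pb}, $V^K$ converges in $L^\infty L^2_{\rm loc}$. We may therefore pass to the limit in
\[
\pa_tF^K+V^K\cdot\pa F^K=iH^K .
\]
The limit solves SMCF almost everywhere, and at $t=0$ it is a bi-Lipschitz reparametrization of $F_0$. This proves the existence assertion in Remark~\ref{rough}; the proofs of (b) and (c) are unchanged.

\begin{proof}[Proof of Corollary~\ref{flat}]
Write $F_0=(x,0)+f$ and $f_n=(1-P_{\le-n})f$. Then $f_n\in H^\infty$. Since $\pa f\in L^{2^*}$, we have $\pa f_n\to\pa f$ uniformly. For $n$ large, and then $L$ large, the function $L^{-1}f_n(Lx)$ satisfies \eqref{data}. Apply Theorem~\ref{main} with $u_0=0$ and scale back. Letting $L\to\infty$ in \eqref{curv}, we find that the global solutions with data $(x,0)+f_n$ satisfy
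\[
\sup|\la|\ls(\eta_0\|f\|_{\dot H^{d/2+3}})^{1/2},
\]
uniformly in $n$. After translations, Lemma~\ref{local}(a) and compactness give the required solution.
\end{proof}

\end{document}
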